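\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sN}{\mathsf N}
\newcommand{\cN}{\mathcal N}
\newcommand{\sm}{\mathsf m}
\newcommand{\sn}{\mathsf n}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
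\newcommand{\pv}{\operatorname{p.v.}}

\title{Critical dynamics of matrix models at singular edge points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the scaling limit of the Langevin dynamics of $\beta$-ensembles, $\beta\ge1$, at an edge where the limiting density vanishes to order $2k+\frac12$, $k\ge1$. On the time scale $n^{(4k-1)/(4k+3)}$, the largest particles of the stationary dynamics converge to a universal Markov process. It solves an infinite system of stochastic differential equations with divergent polynomial counterterms. Unlike the Airy line ensemble, it has a discrete spectrum and a spectral gap. In the absence of metastable states, the rescaled eigenvalues of the $n$-particle generator converge to this spectrum. This proves the double scaling of the gap predicted in the Marinari--Parisi quantization of these multicritical models, and gives sharp asymptotics for their Poincar\'e constants. The proof combines a rigidity estimate valid for all states of bounded energy with a monotone coupling.
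\end{abstract}

\section{Introduction and main results}

\subsection{Matrix models and their dynamics}

Fix $\beta\ge1$. Dyson's Brownian motion \cite{Dyson} in a confining potential $V$ is the system
\begin{equation}\label{dbm}
d\lambda_i=\sqrt{\frac2{\beta n}}\,dB_i+\Big(\frac1n\sum_{j\ne i}\frac1{\lambda_i-\lambda_j}-\frac12V'(\lambda_i)\Big)dt,\qquad \lambda_1>\dots>\lambda_n .
\end{equation}
The particles never collide, and the process is reversible for the $\beta$-ensemble
\begin{equation}\label{ens}
d\PP_n=\frac1{Z_n}\prod_{i<j}(\lambda_i-\lambda_j)^\beta\prod_ie^{-\frac{\beta n}2V(\lambda_i)}\,d\lambda .
\end{equation}
For $\beta=2$, \eqref{ens} is the eigenvalue law of the Hermitian matrix model $e^{-n\operatorname{tr}V(\mathsf M)}d\mathsf M$, and \eqref{dbm} is the eigenvalue process of its Langevin dynamics. We always start \eqref{dbm} from \eqref{ens}. We write
\[
0=E_{0,n}\le E_{1,n}\le E_{2,n}\le\cdots
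\]
for the min--max values of the Dirichlet form $\frac1{\beta n}\int|\nabla f|^2d\PP_n$. Thus $1/E_{1,n}$ is the relaxation time.

The empirical measure converges to the equilibrium measure $\mu_V$. For analytic $V$, its density vanishes at an endpoint to order $2k+\frac12$ for some integer $k\ge0$. The generic case is $k=0$ \cite{KM}. The endpoints with $k\ge1$ are the singular edge points, or multicritical points. Throughout,
\[
k\ge1,\qquad \alpha=2k+\tfrac12,\qquad \zeta=\frac{\alpha-1}{\alpha+1}=\frac{4k-1}{4k+3}.
\]

\subsection{Universality at the edge}

At a regular edge, the static statistics are universal for all $\beta$ \cite{BEY,KRV}, and the dynamics converges to the Airy$_\beta$ line ensemble. This limit was constructed by Landon \cite{Landon} for $\beta\ge1$, and by Gorin, Xu and Zhang \cite{GXZ} and Huang and Zhang \cite{HZ} for all $\beta>0$. General potentials are treated in \cite{HZ} and non-stationary initial data in \cite{HXX}. These results require a square-root edge. For infinite systems of stochastic equations with logarithmic interaction, see \cite{AL,KO,Tsai}.

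At a singular edge, the results known to us are static and concern $\beta=2$. Claeys and Vanlessen \cite{CV} proved that for $k=1$ the correlation kernel converges to a kernel built from the equation $P_{\rm I}^2$. The higher kernels and their gap probabilities were studied in \cite{CIK}. Dai, Du and Lu \cite{DDL} recently proved convergence to the $P_{\rm I}^{2k}$ kernel for even potentials and all $k$, and found the constant term of the partition function. For general $\beta$, the existence of a limit is part of a conjecture of Krishnapur, Rider and Vir\'ag \cite{KRV}.

\subsection{Relaxation to equilibrium}

For uniformly convex $V$, the gap $E_{1,n}$ is bounded below \cite{CL}. A potential with a singular edge is not convex, and one expects critical slowing down. Marinari and Parisi \cite{MP} proposed to quantize two-dimensional gravity through a double scaling limit of the generator of \eqref{dbm}. Feinberg \cite{Fe} extended this proposal to the multicritical points, where the generator describes interacting fermions even for $\beta=2$. By a semiclassical argument he predicted that the gap double scales as $n^{-\zeta}$. Here we construct the limiting dynamics, show that it is universal, and prove that the whole low-lying spectrum converges.

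\subsection{Statement of results}

We normalize the support to be $[-1,0]$, with singular edge $0$. The potential may depend on $n$, so that the full multi-scaling window is covered.

\begin{assumptions}\label{ass}
\
\begin{itemize}
\item[(i)] The functions $V_n,V\in C^2(\R)$ are analytic in a fixed complex neighborhood $\mathcal V$ of $[-1,0]$, and $V_n\to V$, $V_n'\to V'$ locally uniformly on $\R$. There is $c>0$ with $\operatorname{sgn}(x)V_n'(x)\ge c$ for all $n$ and all $|x|\ge1/c$.
\item[(ii)] The measure $\mu_V$ has density $\frac2\pi c_V^{\alpha+1}M(x)\sqrt{1+x}\,|x|^\alpha$ on $[-1,0]$. Here $c_V>0$, and $M$ is analytic in $\mathcal V$, positive on $[-1,0]$, and satisfies $M(0)=1$. The Euler--Lagrange inequality is strict outside $[-1,0]$.
\item[(iii)] There are numbers $A_n\sim c_Vn^{2/(4k+3)}$, real polynomials $\Pi_n\to\Pi=2z^{2k+1}+\cdots$ of degree $2k+1$, and real-analytic functions $M_n\to M$ (uniformly on $\mathcal V$) with the following property. The signed density
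\[
\rho_n(x)=-\frac{\sqrt{A_n}}{\pi n}\,M_n(x)\sqrt{\frac{1+x}{|x|}}\;\Pi_n(A_nx),\qquad -1<x<0,
\]
has integral one and satisfies $2\pv\int\frac{\rho_n(y)}{x-y}dy=V_n'(x)$ on $(-1,0)$.
\end{itemize}
\end{assumptions}

For a fixed potential $V_n=V$, condition (iii) holds with $\Pi=2z^{2k+1}$. In general, the lower coefficients of $\Pi$ are the scaling parameters: $\Pi(z)/\sqrt z$ plays the role of the derivative of the phase in the $P_{\rm I}^{2k}$ Riemann--Hilbert problem. The use of signed measures with fixed support follows \cite{CV,DDL}. Every $\Pi$ occurs; see Section \ref{s:ref}.

For $y<0$ put
\[
\varrho_\Pi(y)=-\frac{\Pi(y)}{\pi\sqrt{|y|}},\qquad \cN_\Pi(y)=\int_y^0\varrho_\Pi .
\]
For large $K$, define $\ell_K$ by $\cN_\Pi(-\ell_K)=K$. Let $c_K(u)$ be the analytic continuation to $|u|<\ell_K$ of $\pv\int_{-\ell_K}^0\frac{\varrho_\Pi(y)}{u-y}dy$, $-\ell_K<u<0$.

\begin{theorem}\label{T1}
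For every $\beta\ge1$ and $\Pi$ there is a stationary process $X=(X_1\ge X_2\ge\cdots)$ with continuous paths, whose law depends only on $(\beta,\Pi)$, with the following property. For all potentials satisfying Assumptions \ref{ass} with this $\Pi$, and every $m$,
\[
\Big(A_n\,\lambda_i\big(nA_n^{-2}\,t\big)\Big)_{i\le m}\ \Longrightarrow\ \big(X_i(t)\big)_{i\le m}\qquad\text{in }C([0,\infty),\R^m).
\]
Moreover, $X$ is a weak solution of the system
\begin{equation}\label{isde}
X_i(t)=X_i(0)+\sqrt{\tfrac2\beta}\,B_i(t)+\lim_{K\to\infty}\int_0^t\Big(\sum_{j\le K,\,j\ne i}\frac1{X_i-X_j}-c_K(X_i)\Big)ds,
\end{equation}
where the $B_i$ are independent Brownian motions and the limit is in probability.
\end{theorem}

The time scale $nA_n^{-2}\sim c_V^{-2}n^{\zeta}$ diverges, whereas at a regular edge it is of order $n^{-1/3}$. For $\Pi=2z^{2k+1}$ the counterterm is
\[
c_K(u)=\frac2\pi\sum_{j=0}^{2k}\frac{\ell_K^{\alpha-j}}{\alpha-j}(-u)^j+o(1).
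\]

At finite $n$, a distant well can create exponentially small eigenvalues that have nothing to do with the edge. The following condition excludes such metastable states.
\begin{itemize}
\item[(M)] We have $V'(x)\ne2\int\frac{d\mu_V(y)}{x-y}$ for $x\notin[-1,0]$. Moreover, $\mu_V$ is the only probability measure $\nu$ such that
\[
D_\xi(\nu):=\iint\frac{\xi(x)-\xi(y)}{x-y}\,d\nu\, d\nu-\int V'\xi\,d\nu=0\qquad\text{for all }\xi\in C_c^\infty(\R).
\]
\end{itemize}

\begin{theorem}\label{T2}
\
\begin{itemize}
\item[(a)] The process $X$ is Markov and reversible. The negative of its generator has compact resolvent, with eigenvalues
\[
0=E_0<E_1\le E_2\le\cdots\to\infty
\]
that depend only on $(\beta,\Pi)$. In particular, $X$ mixes exponentially fast in $L^2$.
\item[(b)] Under Assumptions \ref{ass} and {\rm(M)}, for every $m\ge1$,
\[
E_{m,n}=(E_m+o(1))\,c_V^2\,n^{-\frac{4k-1}{4k+3}},\qquad n\to\infty .
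\]
\end{itemize}
\end{theorem}

By contrast, the covariance of the Airy$_2$ process decays only like $t^{-2}$ \cite{Widom}.

\begin{corollary}\label{C}
Let $\beta=2$, and suppose that Assumptions \ref{ass} and {\rm(M)} hold. Let $C_n$ be the best constant in the inequality $\operatorname{Var}f\le C_n\,\E\|\nabla f\|_{\rm HS}^2$ for the measure $e^{-n\operatorname{tr}V_n(\mathsf M)}d\mathsf M$ on Hermitian matrices. Then
\[
C_n\sim(2E_1c_V^2)^{-1}\,n^{-\frac4{4k+3}} .
\]
\end{corollary}

\begin{remark}
Condition (M) holds for the standard multicritical polynomial of degree $2k+2$; see Section \ref{s:ref}. For $k=1$ this is, up to an affine change, the potential $\frac1{20}x^4-\frac4{15}x^3+\frac15x^2+\frac85x$ of \cite{CV}. Its spectral gap is therefore asymptotic to $10^{-4/7}E_1\,n^{-3/7}$.
\end{remark}

\begin{remark}
At a single time, Theorem \ref{T1} gives the existence and universality of the edge limit of \eqref{ens} for every $\beta\ge1$. For $\beta=2$, $k=1$ and fixed analytic $V$, this limit is the $P_{\rm I}^2$ determinantal process by \cite{CV}. We do not address the operator proposed in \cite{KRV}, the case $\beta<1$, or uniqueness for \eqref{isde}. We have no closed formula for the $E_m$.
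\end{remark}

\subsection{Organization of the paper}

Section \ref{s:eq} introduces microscopic coordinates and a family of reference potentials. Section \ref{s:rig} proves rigidity, using loop equations in the spirit of \cite{Joh,BMP}. At a singular edge the usual equation loses too much precision, so we use its divided differences of order $2k$. The resulting estimate holds under every measure $f^2d\PP_n$ with $f$ of bounded energy. Section \ref{s:comp} deduces compactness. Section \ref{s:T1} proves Theorem \ref{T1} from the familiar fact that \eqref{dbm} preserves order. Section \ref{s:T2} proves Theorem \ref{T2} and Corollary \ref{C}. The appendices contain a Liouville theorem and a Hessian bound.

\section{Equilibrium measures}\label{s:eq}

\subsection{Microscopic coordinates}

Write $A=A_n$, $x_i=A\lambda_i$ and $U(x)=\frac n2V_n(x/A)$, and measure time in units of $nA^{-2}$. Then
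\[
dx_i=\sqrt{2/\beta}\,dB_i-\partial_iH\,dt,\qquad H=\sum_iU(x_i)-\sum_{i<j}\log(x_i-x_j),\qquad d\PP_n\propto e^{-\beta H}dx .
\]
Let $\varrho(x)=\frac nA\rho_n(x/A)$, and put
\[
\cN(y)=\int_y^\infty\varrho,\qquad \sN(y)=\#\{j:x_j>y\},\qquad \nu=\sum_j\delta_{x_j}-\varrho\,dx .
\]
By (iii), with principal square roots,
\begin{equation}\label{Y}
Y(z):=\int\frac{\varrho(y)}{z-y}\,dy-U'(z)=-M_n(z/A)\sqrt{1+z/A}\,\frac{\Pi_n(z)}{\sqrt z},\qquad z\in A\mathcal V\setminus[-A,0].
\end{equation}
The fluctuations are described by
\begin{equation}\label{g}
g(z)=\int\frac{d\nu(y)}{z-y}=\int\frac{\sN(y)-\cN(y)}{(z-y)^2}\,dy .
\end{equation}

Let $\cD_j$ be the rectangle $[-(1+j\delta)A,\,j\delta A]\times[-j\delta A,\,j\delta A]$, and let $\cD_j^+$ be its part in the open upper half-plane $\C_+$. We fix $\delta>0$ so small that $M(z/A)$ is analytic and nonzero on $\cD_7$, and that Lemma \ref{hess} holds. From now on $n$ is large, and $c,C$ denote positive constants independent of $n$. We use the notation
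\[
\eta=\im z,\qquad \langle z\rangle=1+|z|,\qquad \omega(z)=\langle z\rangle^\alpha|1+z/A|^{1/2},\qquad \sn(z)=\eta\,\omega(z).
\]
Choose $R_0\ge1$ larger than twice the moduli of the roots of the $\Pi_n$. For $z\in\cD_6^+$ and $x\in[-A,0]$,
\begin{equation}\label{elem}
\begin{gathered}
\eta|Y(z)|\le C(1+\sn(z)),\qquad |Y(z)|\asymp\omega(z)\ \text{ if }|z|\ge R_0,\\
\omega(z)\ge c\eta^\alpha,\qquad \omega(x)\le C\omega(z)\,(|x-z|/\eta)^\alpha .
\end{gathered}
\end{equation}
To see the last two bounds, treat $|z|\le A/2$ and $|z|\ge A/2$ separately.

For fixed $\ell>0$ and $|u|<\ell$, define
\[
\Phi_\ell(u)=\int_{-\infty}^{-\ell}\frac{\cN(y)}{(u-y)^2}\,dy-U'(u).
\]
Off the real axis this equals $Y(u)-\int_{-\ell}^0\cN(y)(u-y)^{-2}dy$. The latter expression converges uniformly on each circle $|u|=\ell'<\ell$, because $\cN\to\cN_\Pi$ also in a complex neighborhood of $-\ell'$. Hence, locally uniformly in the disc,
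\begin{equation}\label{Phi}
\Phi_\ell(u)\to\Phi_{\ell,\Pi}(u)=-\frac{\Pi(u)}{\sqrt u}-\int_{-\ell}^0\frac{\cN_\Pi(y)}{(u-y)^2}\,dy .
\end{equation}
Integration by parts gives $c_K(u)=\frac K{u+\ell_K}-\Phi_{\ell_K,\Pi}(u)$. Since $\int_0^\infty\sqrt t\,(u+t)^{-2}dt=\frac\pi{2\sqrt u}$, we also have, for real $s$,
\begin{equation}\label{shift}
\cN_{\Pi-s}(y)-\cN_\Pi(y)=\frac{2s}\pi\sqrt{|y|},\qquad
\Phi_{\ell,\Pi-s}(u)-\Phi_{\ell,\Pi}(u)=\frac{2s}\pi\int_{-\infty}^{-\ell}\frac{\sqrt{|y|}}{(u-y)^2}\,dy .
\end{equation}

For a small $\eps_0>0$, to be fixed in Proposition \ref{local}, let
\[
\cU=\{x:\ \text{all }x_j\in\cD_1,\ \ \sup|\sN-\cN|\le\eps_0A^{\alpha+1}\}.
\]
The large deviation principles for the empirical measure and for the extreme particles give
\begin{equation}\label{ldp}
\PP_n(\cU^c)\le e^{-cn}.
\end{equation}
See \cite[Theorem 2.6.1]{AGZ} and \cite[Proposition 2.1]{BG}; the proofs are unchanged when $V_n\to V$ as in (i).

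\subsection{Reference potentials}\label{s:ref}

Given $\Pi$ and $|s|\le1$, define $Y$ by the right side of \eqref{Y} with
\[
M_n=1,\qquad \Pi_n(z)=\Pi(z)-s(1+4z/A).
\]
Let $-U'$ be the polynomial part of $Y$ at infinity, with $U(0)=0$. Then $Y+U'$ is the Cauchy transform of the corresponding density $\varrho$. We have
\begin{equation}\label{dsY}
\partial_sY=\frac d{dz}\Big(2\sqrt z\,(1+z/A)^{3/2}\Big),
\end{equation}
which has no $1/z$ term at infinity. So the mass of $\varrho$ does not depend on $s$. It is continuous in $A$ and asymptotic to a constant times $A^{\alpha+1}$, and we choose $A_n$ to make it equal to $n$.

The polynomials $V_n(x)=\frac2nU(A_nx)$ converge to a polynomial $V$ of degree $2k+2$. It satisfies
\[
\int\frac{d\mu_V(y)}{z-y}-\frac12V'(z)=-cz^{2k}\sqrt z\sqrt{1+z}=:Y_0(z).
\]
The function $Y_0$ is negative on $(0,\infty)$ and positive on $(-\infty,-1)$. Thus Assumptions \ref{ass} hold with limit polynomial $\Pi-s$, and so does the first half of (M). For these families, all constants below are uniform in $s$.

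For the second half of (M), suppose that $D_\xi(\nu)=0$ for all $\xi$. Letting $\xi$ tend to a smooth function equal to $\pm1$ near $\pm\infty$ shows that $\int|V'|d\nu<\infty$. We may then take $\xi(x)=1/(z-x)$. The function $Z(z)=\int\frac{d\nu(y)}{z-y}-\frac12V'(z)$ therefore satisfies
\[
Z(z)^2=\frac14V'(z)^2-\int\frac{V'(z)-V'(y)}{z-y}\,d\nu(y).
\]
The same identity holds for $Y_0$ and $\mu_V$. Hence $Z^2-Y_0^2$ is a real polynomial of degree at most $2k-1$, and Lemma \ref{liou} gives $\nu=\mu_V$.

\section{Loop equations and rigidity}\label{s:rig}

All norms are in $L^2(\PP_n)$. We call an event $\Omega$ \emph{$(p,q)$-small} if
\[
\E[f^2\,1_\Omega]\le p\,\|f\|^2+q\,\|\nabla f\|^2\qquad\text{for all }f .
\]
In that case $\PP_n(\Omega)\le p$. The parameters add under unions. A sequence of events is \emph{negligible} if it is $(o(1),o(1))$-small.

\begin{lemma}\label{peierls}
Let $\phi_t$, $0\le t\le t_*$, be increasing bi-Lipschitz maps of $\R$ onto itself, differentiable in $t$, with $\phi_0={\rm id}$. Let them act on each coordinate, and put
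\[
J_t(x)=e^{\beta H(x)-\beta H(\phi_tx)}\prod_j\phi_t'(x_j).
\]
If $J_t\ge e^{at}$ and $|\partial_t\phi_tx|^2\le b$ on $\Omega$ for all $t$, with $a>0$, then $\Omega$ is $(2e^{-at_*},\,2bt_*/a)$-small.
\end{lemma}

\begin{proof}
On $\Omega$ we have $f(x)^2\le2f(\phi_{t_*}x)^2+2bt_*\int_0^{t_*}|\nabla f|^2(\phi_tx)\,dt$. For $G\ge0$, a change of variables gives $\E[1_\Omega\,G\circ\phi_t]\le e^{-at}\,\E G$.
\end{proof}

If $\phi_t$ is the flow of a smooth field $\xi$, then $\partial_t\log J_t=\beta P_\xi(\phi_tx)$, where
\[
P_\xi=\frac1\beta\sum_j\xi'(x_j)-\sum_j\xi(x_j)\,\partial_jH .
\]
For analytic $\xi$, the residue theorem gives
\begin{equation}\label{loop}
P_\xi=\frac1{4\pi i}\oint\xi\,(Y+g)^2\,dw+\Big(\frac1\beta-\frac12\Big)\sum_j\xi'(x_j).
\end{equation}
The contour surrounds the particles and $[-A,0]$, but no singularity of $\xi$ or $U$.

\subsection{The local law}

Let $\gamma=1/(8\alpha)$. For $r\ge1$ define
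\[
\sm_r(z)=r^{\alpha+1}\big[(1+|z|/r)^\gamma+(r/\eta)^\gamma\big],\qquad
\cS_r=\{x\in\cU:\ \eta|g|\le\sm_r\text{ on }\C_+\}.
\]
Then $\sm_r$ increases with $r$, and $\sm_{r/2}\ge c\,\sm_r$. We abbreviate $\sm=\sm_r$ and put
\[
B=\frac{\sm(\sm+\sn)}{\eta^2},\qquad F(z)=\frac{2Yg+g^2}{M_n(z/A)},\qquad
F[z,z']=\frac{\eta^{2k}}{2\pi i}\oint\frac{F(w)\,dw}{(w-z)^{2k}(w-z')} .
\]
Here $z'\in\{z,\bar z\}$, and the contour consists of the circles of radius $\eta/2$ about $z$ and $\bar z$.

We need one consequence of the maximum principle. Suppose that the particles lie in $\cD_1$, that $r\le A$, and that $\eta|g|\le\vartheta\,\sm$ on the upper half of $\partial\cD_2$. Let $x_\pm$ be the real points of $\partial\cD_2$. The function $g(z)(z-x_+)^2(z-x_-)^2(z+A/2)^{-2}$ is bounded and analytic outside $\cD_2$, and is $O(\vartheta A\,\sm(iA))$ on $\partial\cD_2$. Hence
\begin{equation}\label{max}
|g(z)|\le C\vartheta A\,\sm(iA)\,|z|^{-2}\qquad\text{outside }\cD_3 .
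\end{equation}

\begin{lemma}\label{stab}
There is $\eps_1>0$, independent of $\eps_0$, with the following property. Let $1/\eps_1\le r\le\eps_1A$ and $x\in\cS_r$. If $|F[z,z']|\le\eps_1B(z)$ for all $z\in\cD_3^+$ and $z'\in\{z,\bar z\}$, then $x\in\cS_{r/2}$.
\end{lemma}

\begin{proof}
Consider a sequence of configurations satisfying the hypotheses with $\eps_1\to0$. It suffices to show that $\sup_{\C_+}\eta|g|/\sm\to0$ along a subsequence.

\emph{Step 1: the scale $r$.} The functions $r^{-\alpha}g(rz)$ are bounded by $\sm_1(z)/\eta$. Along a subsequence they converge on $\C\setminus\R$ to a function $\hat g$. Put $Y_0=-2z^\alpha$ and $Z=Y_0+\hat g$. Then $r^{-2\alpha}F(rz)\to Z^2-Y_0^2$.

The hypothesis with $z'=z$ shows that $Z^2-Y_0^2$ is a polynomial $p$ of degree at most $2k-1$ on $\C_+$. The hypothesis with $z'=\bar z$ shows that $\overline{p(z)}=p(\bar z)$, so $p$ is real. Because of the uniform bound, the boundary values on $\R$ converge as distributions. Also $-\frac1\pi\im(Y+g)(\cdot+i0)=\sum\delta_{x_j}\ge0$. Hence $\im Z\le0$ on $\R$. Finally, $\hat g=o(Y_0)$ along the imaginary axis. Lemma \ref{liou} gives $\hat g=0$. In particular, $F^{(j)}(ir)=o(r^{2\alpha-j})$ for $j<2k$.

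\emph{Step 2: $F=o(B)$ uniformly on $\cD_3^+$.} Given $z$, let $h=\min(r+|z|,3\delta A)$ and $z^*=\re z+ih$. Apply Taylor's formula with integral remainder along the polygonal path $ir\to ih\to z^*\to z$. By hypothesis, $F^{(2k)}(w)=o(B(w)(\im w)^{-2k})$.

We have $B(iu)\asymp r^{2\alpha}(u/r)^{\alpha+\gamma-1}$ for $r\le u\le h$, and $\alpha+\gamma-1>2k-1$. So the Taylor polynomial and the first two segments contribute $o(B(ih))$. Moreover $B(ih)\le CB(z^*)$.

On the last segment, at $w=\re z+iu$, we have $\sm(w)\le C\sm(z)$. If $|z|\le r$, then $\sn(w)\le C\sm(z)$. If $|z|\ge r$, then $\omega(w)\le C\omega(z)(u/\eta)^{1/2}$. In both cases $B(w)\le C(\eta/u)^{1/2}B(z)$. In particular $B(z^*)\le CB(z)$, and this segment contributes $o\big(\int_\eta^hB(w)\,du/u\big)=o(B(z))$.

\emph{Step 3: the choice of root.} Put $a=\eta g/\sm$ and $b=\eta Y/\sm$. Then $|a|\le1$, and Step 2 gives
\[
|a|\,|a+2b|=o(1)(1+|b|).
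\]
Suppose that $|a|\ge c$ at some points $z\in\cD_3^+$ along the sequence. At these points $|b|\ge c/3$ and $g/Y=-2+o(1)$. In particular $|z|\ge c'r$.

Along the segment from $z$ to $z^*$, the function $\sn$ increases and $\sm\le C\sm(z)$. So $|b|$ stays bounded below, and $g/Y$ stays close to $\{0,-2\}$. By continuity, $g/Y=-2+o(1)$ at $z^*$. But there $|g/Y|\le C(r/h)^{\alpha+1-\gamma}$, which tends to zero if $h/r\to\infty$. If $h/r$ stays bounded, then $g/Y\to0$ at $z^*$ by Step 1. This is a contradiction.

Thus $\eta|g|=o(\sm)$ on $\cD_3^+$. By \eqref{max}, the same holds on all of $\C_+$.
\end{proof}

\begin{proposition}\label{local}
If $\eps_0$ is small enough, then $\cU\setminus\cS_r$ is $(Ce^{-r},C/r)$-small for all $r\ge r_0$.
\end{proposition}

\begin{proof}
By \eqref{g}, $\eta|g|\le\pi\eps_0A^{\alpha+1}$ on $\cU$. So $\cS_r=\cU$ for $r\ge\eps_1A/2$ if $\eps_0$ is small. By a dyadic decomposition, it suffices to treat $\cS_r\setminus\cS_{r/2}$ for $r_0\le r\le\eps_1A$.

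On $\cS_r$ we have $|F|\le CB(z)$ within distance $3\eta/4$ of $z$ and $\bar z$. Take a net in $\cD_3^+$ of small fixed mesh in the hyperbolic metric. By Lemma \ref{stab} and Cauchy's estimates, $\cS_r\setminus\cS_{r/2}$ is covered by the events
\[
\Omega=\cS_r\cap\big\{-\re(\sigma F[z,z'])\ge\eps_1B(z)/4\big\},
\]
with $z$ in the net, $z'\in\{z,\bar z\}$ and $\sigma^4=1$. Fix one of them, and evaluate $\sm,\sn$ at $z$. Let
\[
\xi(w)=\frac{\eta^{2k+2}}{M_n(w/A)(w-z)^{2k}(w-z')},\qquad
S=\sum_j\frac{\eta^{2k+2}}{|x_j-z|^{2k+2}} .
\]
The summand of $S$ is a rational function of $x_j$ with poles at $z$ and $\bar z$. Its integral against $\nu$ is a contour integral of $g$, hence $O(\sm)$. Its integral against $|\varrho|$ is $O(1+\sn)$ by \eqref{elem}, since $2k+2-\alpha>1$. Therefore
\[
S\le C(\sm+\sn).
\]

Now use \eqref{loop}. The last sum there is $O(S)$. The function $Y^2$ has at most a simple pole, at $0$, which contributes $O(|\xi(0)|)=O(\sn)$ by \eqref{elem}. In the remaining terms, move the contour to $\Gamma=\partial\cD_6$. We have $\oint_\Gamma\xi Yg\,dw=0$, because $\xi Y$ is analytic and bounded outside $\Gamma$ and $g=O(w^{-2})$. This gives
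\begin{equation}\label{key}
P_\xi=-\frac{\eta^2}2F[z,z']+\frac1{4\pi i}\oint_\Gamma\xi g^2\,dw+O(S+\sn).
\end{equation}
The integral is at most $C(\eta/A)^{2k+2}(A\sup_\Gamma|g|)^2$. On $\Gamma$, \eqref{max} gives $A|g|\le C(A/\eta)^\gamma\sm$, and the definition of $\cU$ gives $A|g|\le C\eps_0A^{\alpha+1}$. Hence the integral is at most
\[
C\eps_0\,\sm\,\eta^{\alpha+1}(\eta/A)^{1/2-\gamma}\le C\eps_0\,\sm\,\sn .
\]

Let $\phi_t$ be the flow of $\re(\sigma\xi)$, cut off outside $\cD_3$. Run it up to time $t_*=\eps_2\sm/(\sm+\sn)$, with $\eps_2$ small. Each particle moves by $O(\eps_2\eta)$, so $S$ changes by at most a bounded factor. We have $|\partial_tg|\le CS/\eta$ on the two circles, and $|\partial_tg|\le CS/A$ on $\Gamma$. So $g$ changes by $O(\eps_2\sm/\eta)$ on the circles and by $O(\eps_2\sm/A)$ on $\Gamma$.

Choose $\eps_0$, $\eps_2$ and $1/r_0$ small in terms of $\eps_1$. Then \eqref{key} shows that $\re(\sigma P_\xi)\ge c\,\sm(\sm+\sn)$ along the whole flow line from any point of $\Omega$. Also $|\partial_t\phi_tx|^2\le C\eta^2S$. By Lemma \ref{peierls}, $\Omega$ is $\big(2e^{-c\sm^2},\,C\eta^2/(\sm+\sn)\big)$-small.

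Sums over the net are bounded by integrals against $C\,d^2z/\eta^2$ over $\cD_4^+$. The first parameters add up to at most $Ce^{-r}$. The second add up to at most
\[
C\int_{\cD_4^+}\frac{d^2z}{\sm+\sn}\le Cr^{-(\alpha+1)/3}\int_{\cD_4^+}(\eta\,\omega)^{-2/3}\,d^2z\le\frac Cr .
\]
The last integral is bounded uniformly in $n$ because $\alpha>2$.
\end{proof}

\subsection{Outliers and the counting function}

The next lemma is an iteration of De Giorgi type.

\begin{lemma}\label{out}
There is an absolute constant $\eps>0$ with the following property. Let $y_0\in\R$, $R>0$ and $N\ge1$. Let $\Omega$ be the event that $x_1\ge y_0+3R$, that $\sN(y_0)\le\eps N$, and that
\[
\sum_{x_j\le y_0}\frac1{y-x_j}-U'(y)\le-\frac NR\qquad\text{for }y_0+R\le y\le x_1 .
\]
Then $\Omega$ is $(Ce^{-c\sqrt N},\,CR^2/N)$-small.
\end{lemma}

\begin{proof}
For $l\ge0$ put $L_l=y_0+3R-2^{1-l}R$, $d_l=L_{l+1}-L_l=2^{-l}R$ and $m_l=\sN(L_l)$. On $\Omega$, all $m_l\ge1$. Split $\Omega$ according to the first $l\ge1$ for which $m_{l+1}>\eps8^{-l}N$. Then $m_i\le\eps8^{1-i}N$ for $i\le l$. In particular $8^l\le CN$.

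Use $\phi_t(y)=y-t\xi(y)$ for $t\le\frac12$, where $\xi(y)=\min((y-L_l)_+,d_l)$. The moving particles stay above $L_l$. The force exerted on each of them by the particles in $(y_0,L_{l-1}]$ is at most $\sum_iC\eps8^{-i}N/d_i\le C\eps N/R$. Each pair of particles above $L_{l-1}$, and each Jacobian factor, contributes at least $-C$ to $\beta^{-1}\partial_t\log J_t$. Since $m_{l-1}^2\le C\eps8^{-l}Nm_{l+1}$, we get for small $\eps$
\[
\beta^{-1}\partial_t\log J_t\ge\frac N{2R}\,d_lm_{l+1}-Cm_{l-1}^2\ge\frac14\,2^{-l}Nm_{l+1}.
\]
Here $m_{l+1}\ge\bar m:=\max(1,\eps8^{-l}N)$, and the squared speed is at most $m_ld_l^2\le8\bar m\,4^{-l}R^2$. By Lemma \ref{peierls}, this part of $\Omega$ is $(2e^{-cN^{2/3}},\,C2^{-l}R^2/N)$-small. Now sum over $l$.
\end{proof}

Define
\[
\cB_T=\big\{x:\ x_1\le T,\quad x_n\ge-(1+\delta)A,\quad |\sN(y)-\cN(y)|\le T\langle y\rangle^{1/8}\ \text{for all }y\big\}.
\]
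A bound on $\sN(y)$ is a bound on a single ordered particle, so $\cB_T$ is convex.

\begin{proposition}\label{rigid}
The event $\cU\setminus\cB_T$ is $(Ce^{-T^c},CT^{-c})$-small for all $T\ge T_0$.
\end{proposition}

\begin{proof}
Let $x\in\cS_r$ and $x_1\le R$, where $R\ge r$. We claim that
\begin{equation}\label{count}
|\sN(y)-\cN(y)|\le Cr^{\alpha+2}(R+|y|)^{1/8}.
\end{equation}
Put $L=R+|y|$ and $\eta_0=L^{-\alpha}$. Let $\varphi$ rise smoothly from $0$ to $1$ on $[y,y+\eta_0]$ and return to $0$ on $[2L,3L]$. Then $\sN(y+\eta_0)\le\sum\varphi(x_j)\le\sN(y)$ and $\int\varphi\varrho=\cN(y)+O(1)$.

Extend $\varphi$ to the complex plane by
\[
\tilde\varphi(u+i\eta)=\big(\varphi(u)+i\eta\varphi'(u)\chi(\eta/\eta_u)\big)\chi(\eta/L).
\]
Here $\chi$ is an even cutoff, $\eta_u=\eta_0$ on the first transition interval, and $\eta_u=L$ on the second. The Helffer--Sj\"ostrand formula gives
\[
\Big|\int\varphi\,d\nu\Big|\le C\int_{\C_+}|\bar\partial\tilde\varphi|\,\frac{\sm}\eta\,d^2z\le Cr^{\alpha+1}\big[(L/r)^\gamma\log(L/\eta_0)+(r/\eta_0)^\gamma\big].
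\]
Since $\alpha\gamma=1/8$, this proves \eqref{count}.

Next consider $\cS_r\cap\{4R\le x_1\le8R\}$ with $R\ge r^2$. By \eqref{count}, $\sN(R)\le Cr^{\alpha+2}R^{1/8}$. For $2R\le y\le x_1$,
\[
\sum_{x_j\le R}\frac1{y-x_j}-U'(y)\le Y(y)+\int_{-\infty}^R\frac{|\sN-\cN|(u)}{(y-u)^2}\,du\le-cR^\alpha .
\]
So for large $r$, Lemma \ref{out} applies with $y_0=R$ and $N=cR^{\alpha+1}$. Summing over dyadic $R$, we see that $\cS_r\cap\{x_1\ge4r^2\}$ is $(Ce^{-r},C/r)$-small. The rest of $\cS_r$ lies in $\cB_T$ with $T=Cr^{\alpha+3}$, by \eqref{count}. Proposition \ref{local} completes the proof.
\end{proof}

\begin{proposition}\label{global}
Under {\rm(M)}, the event $\cU^c$ is negligible.
\end{proposition}

\begin{proof}
Let $\nu_n=\frac1n\sum\delta_{\lambda_j}$. We use the flow of the field $A\xi(\cdot/A)$ with $\xi$ bounded, whose squared speed is $O(nA^2)$. Since $A^2/n\to0$, Lemma \ref{peierls} shows that an event is negligible if $\partial_t\log J_t\ge cn^2$ on it during a fixed time.

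For $\xi\in C_c^\infty$, we have $\partial_t\log J_t=\frac{\beta n^2}2(D_\xi(\nu_n)+o(1))$ along the flow, and $D_\xi$ is uniformly continuous along the flow. So $\{|D_\xi(\nu_n)|>\eps\}$ is negligible for every $\eps>0$.

For large $L$, take a nonincreasing $\xi$ that vanishes on $[-L,L]$, equals $\mp1$ on $\pm[2L,\infty)$, and satisfies $|\xi'|\le2/L$. By (i), $\partial_t\log J_t\ge n^2\big(c\,\nu_n(|\lambda|\ge2L)-C/L\big)$. So $\{\nu_n(|\lambda|\ge3L)>C'/L\}$ is negligible.

Choose a countable family of such events, using all large integers $L$, all $\eps=1/j$, and a dense set of $\xi$. Suppose that the $j$-th term of a sequence of probability measures avoids the first $j$ events. By Prokhorov's theorem and (M), the sequence converges to $\mu_V$. Hence, for each $\eps>0$ and large $n$, finitely many of the events cover $\{\sup|\sN-\cN|>\eps n\}$. This event is therefore negligible.

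On its complement, with $\eps$ small, apply Lemma \ref{out} with $y_0=R=\delta A/4$ and $N=cn$. The hypothesis on the force holds because, by (i) and (M), $\int\frac{d\mu_V(u)}{y-u}-\frac12V_n'(y)\le-c$ for $y\ge\delta/2$. So $\{x_1>\delta A\}$ is negligible. The left edge is treated by reflection.
\end{proof}

\section{Compactness}\label{s:comp}

\begin{proposition}\label{compact}
Assume {\rm(M)}.
\begin{itemize}
\item[(a)] For large $n$ and all $f$, we have $\operatorname{Var}f\le C\|\nabla f\|^2$.
\item[(b)] For every $\eps>0$ there are $K$ and $C_\eps$ such that, for large $n$, every $f$ with $\|f\|^2+\|\nabla f\|^2\le1$ lies within $\eps$ in $L^2(\PP_n)$ of a function $G(x_1,\dots,x_K)$ whose supremum and Lipschitz constant are at most $C_\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
By Propositions \ref{rigid} and \ref{global}, $\cB_T^c$ is $(\eps,\eps)$-small when $T$ and $n$ are large. On $\cB_T$ we use a noisy observation, as in stochastic localization \cite{Eldan}. Let $x$ have law $\PP_T=\PP_n(\cdot\,|\,\cB_T)$, and let
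\[
y=(x_1,\dots,x_K)+\sqrt t\,Z,
\]
where $Z$ is an independent standard Gaussian vector.

Take $t$ small and then $K$ large. By Lemma \ref{hess}, the conditional law of $x$ given $y$ has a potential with Hessian at least $1/(2t)$ on the convex set $\cB_T$. By the Brascamp--Lieb inequality \cite{BL}, it satisfies a Poincar\'e inequality with constant $2t$. Put $Qf=\E_T[\,\E_T[f|y]\,|\,x]$. Then $Q$ is a symmetric Markov operator with $0\le Q\le1$, and
\begin{equation}\label{Q}
\|f-Qf\|_T^2\le\langle f,(1-Q)f\rangle_T=\E_T\operatorname{Var}(f|y)\le2t\,\|\nabla f\|_T^2 .
\end{equation}

The kernel of $Q$ with respect to $\PP_T$ is $\int p(y-x)\,p(y-x')\,q(y)^{-1}dy$. Here $p$ is the density of $\sqrt t\,Z$, evaluated on the first $K$ coordinates, and $q$ is the density of $y$. On $\cB_T$ these coordinates are bounded uniformly in $n$. So $q\le\sup p$ and $p(y-x')/q(y)\le e^{C(1+|y|)}$. Hence the kernel lies between two positive constants independent of $n$.

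The lower bound and \eqref{Q} give $\operatorname{Var}_Tf\le C\|\nabla f\|_T^2$. If $\E_Tf=0$ and $\cB_T^c$ is $(\frac12,\frac12)$-small, it follows that $\|f\|^2\le C\|\nabla f\|^2$. This proves (a).

For (b), the upper bound and \eqref{Q} show that $f$ is within $\eps/2$ of the function $1_{\cB_T}Qf$, for suitable $T$ and $t$. This function is bounded by some $C_1$. So $f$ is also within $\eps/2$ of its truncation $f_1$ at level $C_1$. Repeat the construction for $f_1$, with $T$ so large that $C_1^2\,\PP_n(\cB_T^c)$ is small. Now $G=Qf_1$ is a Gaussian convolution of a function on $\R^K$ bounded by $C_1$. It is bounded by $C_1$ everywhere and has Lipschitz constant at most $C_1/\sqrt t$. By \eqref{Q}, it is within $\eps/2$ of $f_1$ if $t$ is small.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{s:T1}

Condition (M) is not used in this section.

\subsection{Tightness}

The process is stationary and reversible. Subtracting the equation for its time reversal from the forward equation cancels the drift (the Lyons--Zheng decomposition \cite{LZ}). Thus, on $[0,t_0]$, each increment of $x_i$ is half the sum of a forward and a backward Brownian increment. This gives a Gaussian modulus of continuity, uniformly in $i$ and $n$. Together with \eqref{ldp} and Proposition \ref{rigid}, it shows that each path $x_i(\cdot)$ is tight. Let
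\[
\cG_L=\big\{x:\ x_1\le L,\quad |\sN(y)-\cN(y)|\le(L+|y|)^{1/4}\ \text{for all }y\big\}.
\]

\begin{lemma}\label{time}
For each $t_0$, $\ \displaystyle\lim_{L\to\infty}\limsup_{n\to\infty}\PP\big(x(t)\notin\cG_L\text{ for some }t\le t_0\big)=0$.
\end{lemma}

\begin{proof}
Let $\ell$ run over $L,2L,4L,\dots$, up to the first value exceeding $4A$. For each $\ell$, take a time grid of mesh $\ell^{-3\alpha}$. Outside an event of probability $C\ell^C(e^{-\ell^c}+e^{-cn})$, two things hold. First, $x\in\cB_{\ell^{1/9}}$ at all grid times. Second, each of the first $C\ell^{\alpha+1}$ particles moves by at most $\ell^{-\alpha}$ between consecutive grid times.

Near $[-\ell,\ell]$, the function $\cN$ varies by $O(1)$ over distances $\ell^{-\alpha}$. So at all times $x_1\le\ell^{1/9}+1$, and
\[
|\sN-\cN|\le C\ell^{1/9+1/8}\le(\ell/2)^{1/4}\qquad\text{on }[-\ell,\ell].
\]
For the last $\ell$, all particles lie in $[-\ell,\ell]$. Now sum the probabilities over $\ell$.
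\end{proof}

\subsection{Comparison}

The force exerted at $u>x_{K+1}$ by the potential and by the \emph{tail} $(x_j)_{j>K}$ is
\[
b_K(u)=\sum_{j>K}\frac1{u-x_j}-U'(u).
\]
For $|u|<\ell$, integration by parts gives
\begin{equation}\label{force}
b_K(u)=\int\frac{(\sN(y)-K)_+-(\cN(y)-K)1_{y<-\ell}}{(u-y)^2}\,dy-\frac K{u+\ell}+\Phi_\ell(u).
\end{equation}

\begin{lemma}\label{compare}
Let $x$ and $\tilde x$ come from two sequences satisfying Assumptions \ref{ass}, with the same $\beta$ and with limit polynomials $\Pi$ and $\Pi-s$, where $s>0$. Fix $m,t_0,\eps$. If both particle numbers are large enough, the two stationary processes can be coupled so that, with probability at least $1-\eps$,
\[
x_i(t)\le\tilde x_i(t)\qquad\text{for all }i\le m,\ t\le t_0 .
\]
\end{lemma}

\begin{proof}
Fix a large $L$, let $K=\lfloor\cN_\Pi(-L)\rfloor$, and then take both particle numbers large. Suppose that $x\in\cG_L$ and $\tilde x\in\tilde\cG_L$. Then $x_{K+1}$ and $\tilde x_{K+1}$ lie in $[-3L/2,-L/2]$. By \eqref{shift}, and since $s\sqrt L\gg L^{1/4}$, we have $\tilde\sN\ge\sN$ on $[-2L,-L/2]$. So $(\tilde\sN-K)_+\ge(\sN-K)_+$ on $[-2L,\infty)$. Now \eqref{force} with $\ell=2L$, together with \eqref{Phi} and \eqref{shift}, gives
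\begin{equation}\label{order}
\tilde x_{K+1}\ge x_{K+1},\qquad \tilde b_K(u)-b_K(u)\ge csL^{-1/2}-CL^{-3/4}>0\quad\text{for }\tilde x_{K+1}<u\le L .
\end{equation}
These inequalities involve only the two tails.

At time zero, sample the tails independently. With probability close to one, they satisfy \eqref{order}. Given the tails, condition also on $x_1,\tilde x_1\le L$; this changes the laws little in total variation. The first $K$ particles then have densities $p$ and $\tilde p$, where
\[
p(v)\propto1_{\{L\ge v_1>\dots>v_K>x_{K+1}\}}\prod_{i<j}(v_i-v_j)^\beta\prod_i\exp\Big(\beta\int_0^{v_i}b_K\Big),
\]
and similarly for $\tilde p$. The function $\log(v_i-v_j)$ has a positive mixed derivative. Together with \eqref{order}, this gives
\[
\tilde p(u\vee v)\,p(u\wedge v)\ge\tilde p(u)\,p(v).
\]
By the Holley--Preston theorem \cite{Preston}, this inequality implies that $\tilde p$ stochastically dominates $p$. So with probability close to one we can arrange $x_i(0)\le\tilde x_i(0)$ for all $i\le K$.

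Now drive $x_i$ and $\tilde x_i$ by the same Brownian motion. The differences $\Delta_i=\tilde x_i-x_i$ are $C^1$ in time. By Lemma \ref{time}, we may assume that \eqref{order} holds and that $x_1,\tilde x_1\le L$ on $[0,t_0]$. Suppose that at some time $\Delta_j\ge0$ for all $j\le K$, and $\Delta_i=0$ for some $i\le K$. Then
\[
\dot\Delta_i=\sum_{j\le K,\,j\ne i}\frac{\Delta_j}{(\tilde x_i-\tilde x_j)(x_i-x_j)}+\tilde b_K(x_i)-b_K(x_i)>0 .
\]
So the order is never lost.
\end{proof}

\begin{lemma}\label{lip}
For the reference potentials of Section \ref{s:ref}, we have $|\partial_s\,\E\arctan x_i|\le C$ for all $i$, all $|s|\le1$ and all large $n$.
\end{lemma}

\begin{proof}
Let $W$ be the polynomial part of $2\sqrt w\,(1+w/A)^{3/2}$ at infinity. By \eqref{dsY}, the derivative equals $\beta\operatorname{Cov}(\arctan x_i,\int W\,d\nu)$. Take
\[
\xi(w)=\frac{1+w/A}{(1+w^2)^k},
\]
which is bounded on $\R$. By \eqref{Y}, the polynomial part of $\xi Y$ is $-W+a_1A^{-3/2}w+\text{const}$, with $a_1$ bounded. Move the contour in \eqref{loop} to infinity, picking up the residues at the poles $\pm\sqrt{-1}$ of $\xi$. This gives
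\[
\int W\,d\nu=-P_\xi+\text{const}+\mathcal R,\qquad
|\mathcal R|\le C\sup_{|w-\sqrt{-1}|=1/2}\big(|g|+|g|^2\big)+CA^{-3/2}\Big|\int y\,d\nu\Big| .
\]
On $\cB_T$, \eqref{g} shows that $|\mathcal R|\le CT^3$. On $\cU^c$, we have $|\mathcal R|\le Cn^2+C\sum|x_j|$. Also $\E\sum x_j^2\le n^C$, because $\E\sum x_jU'(x_j)=O(n^2)$. So Proposition \ref{rigid} and \eqref{ldp} give $\E|\mathcal R|\le C$. Finally, integration by parts gives $\E P_\xi=0$ and
\[
\E[P_\xi\arctan x_i]=-\frac1\beta\,\E\frac{\xi(x_i)}{1+x_i^2}=O(1).\qedhere
\]
\end{proof}

\subsection{Convergence}

Fix $m$, $t_0$ and $\eps\in(0,1)$. Let $x^\pm$ be the reference processes with $s=\pm\eps$ and $N$ particles. For $n$ and $N$ large, Lemma \ref{compare} applies to the pairs $(x^-,x)$ and $(x,x^+)$. The first comparison and Lemma \ref{lip} give
\[
\E\arctan x_i\ge\E\arctan x_i^--\pi\eps\ge\E\arctan x_i^+-C\eps .
\]
In the coupling of $x$ with $x^+$, we have $x_i(t)\le x_i^+(t)$ outside an event of probability $\eps$. By stationarity, it follows that
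\[
\E\,|\arctan x_i^+(t)-\arctan x_i(t)|\le C\eps,\qquad i\le m,\ t\le t_0 .
\]
Now take two subsequential limits, possibly of different sequences of potentials with the same $\Pi$. Their finite-dimensional distributions are within $O(\eps)$ of those of one and the same process $x^+$. Since $\eps$ is arbitrary, they coincide. Together with tightness, this proves the convergence in Theorem \ref{T1}.

\subsection{The limiting equation}

Fix $i$, let $L$ be large, and put $K=\lfloor\cN_\Pi(-L)\rfloor>i$. Condition on the $x_j$ with $j>i$ and on the differences $x_j-x_i$ with $j<i$. Let $p$ be the conditional density of the gap $d=x_i-x_{i+1}$.

Suppose that the configuration with gap $d$ lies in $\cG_L$. By \eqref{force}, $b_K\ge-C_L$ on $(x_{K+1},L+1]$. Shifting the first $i$ particles to the right, we get
\[
(\log p)'(d')\ge\frac\beta{d'}-C_L\qquad\text{for }d\le d'\le d+1 .
\]
Integrating $p$ over $[d+\frac12,d+1]$ gives $p(d)\le C_L\min(1,d^\beta)$. Hence
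\begin{equation}\label{gap}
\PP_n(\cG_L,\ x_i-x_{i+1}\in I)\le C_L\int_I\min(1,d^\beta)\,\mathrm dd\qquad\text{for }I\subset(0,\infty).
\end{equation}

Pass to a subsequence along which the particles and their Brownian motions converge jointly. By \eqref{gap} and Lemma \ref{time}, truncating $1/(x_i-x_j)$ at a high level changes its time integral by an amount that is small in probability, uniformly in $n$. So these integrals converge as well.

Finally, use \eqref{force} with $\ell=\ell_K$, for any $K$ that is large compared with $L$. On $\cG_L$ and for large $n$, the numerator vanishes for $y\ge-\ell/2$ and is $O(|y|^{1/4})$ elsewhere. Thus
\[
b_K(x_i)=-c_K(x_i)+O(\ell_K^{-3/4}).
\]
Letting $n\to\infty$, then $K\to\infty$, and then $L\to\infty$ proves \eqref{isde}.\qed

\section{Proof of Theorem \ref{T2} and Corollary \ref{C}}\label{s:T2}

Take any sequence satisfying Assumptions \ref{ass} and (M). By Section \ref{s:ref}, such a sequence exists for every $\Pi$. Let $P^n_t$ be the semigroup in microscopic units. Its Dirichlet form is $\beta^{-1}\|\nabla f\|^2$, with min--max values $nA^{-2}E_{m,n}$. Let $\PP_\infty$ be the law of $X(0)$.

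Call a bounded Lipschitz function of finitely many coordinates a \emph{test function}. We say that $f_n\in L^2(\PP_n)$ converges to $f\in L^2(\PP_\infty)$ if, for each $\eps>0$, some test function $G$ satisfies
\[
\|f-G\|\le\eps,\qquad \limsup_n\|f_n-G\|\le\eps .
\]
Inner products pass to the limit under this convergence, and it is preserved by multiplication by test functions. By Proposition \ref{compact}(b), tightness and the Arzel\`a--Ascoli theorem, every sequence of bounded norm and energy has a convergent subsequence.

In particular, for each $\Lambda$, the spectral subspace of $[0,\Lambda]$ has dimension bounded uniformly for large $n$. So along a subsequence,
\[
nA^{-2}E_{m,n}\to E_m\in[0,\infty]\quad\text{for all }m,\qquad\text{and}\qquad E_m\to\infty .
\]
Along a further subsequence, the eigenfunctions with $E_m<\infty$ converge to an orthonormal system $(\psi_m)$. Proposition \ref{compact}(a) gives $E_1>0$.

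The spectral mass of a test function $G$ above $\Lambda$ is at most $C_G/\Lambda$, uniformly in $n$. This has two consequences. First, $(\psi_m)$ is a basis of $L^2(\PP_\infty)$. Second, if $f_n$ converges to $f$, then $P_t^nf_n$ converges to
\[
P_tf:=\sum_me^{-tE_m}\langle f,\psi_m\rangle\psi_m .
\]
By \eqref{gap}, the law of $X_1-X_2$ has no atoms. So $L^2(\PP_\infty)$ is infinite-dimensional, and all $E_m$ are finite.

For test functions $G_j$ and times $t_0<\dots<t_l$, Theorem \ref{T1} now gives
\[
\E\prod_{j=0}^lG_j(X(t_j))=\big\langle G_0,\,P_{t_1-t_0}G_1\cdots P_{t_l-t_{l-1}}G_l\big\rangle .
\]
Thus $X$ is Markov, with the self-adjoint semigroup $P_t$. This proves (a). The semigroup is determined by the law of $X$. Hence the $E_m$ depend neither on the subsequence nor on the potentials. Since $nA^{-2}\sim c_V^{-2}n^\zeta$, this proves (b).\qed

\medskip
\noindent\textbf{Proof of Corollary \ref{C}.} Write $f=f_0+f_1$, where $f_0$ is the average of $f$ over unitary conjugations. Both the variance and the energy $\mathcal E(f)=\E\|\nabla f\|^2_{\rm HS}$ split accordingly. For invariant functions, the best constant is $(2nE_{1,n})^{-1}$. By Theorem \ref{T2}, this has the claimed asymptotics, and it is of order $A^{-2}$.

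Let $\bar f(x)$ be the root mean square of $f_1$ over the orbit with spectrum $x/A$. Then $\|\nabla\bar f\|^2\le A^{-2}\mathcal E(f_1)$. The group $SU(n)$ has Poincar\'e constant $O(1/n)$ \cite[Section 4.4]{AGZ}, and the matrices with spectrum in $\cU$ have bounded norm. Hence $\E[\bar f^21_\cU]\le Cn^{-1}\mathcal E(f_1)$. By Proposition \ref{global},
\[
\|\bar f\|^2\le Cn^{-1}\mathcal E(f_1)+o(1)\big(\|\bar f\|^2+A^{-2}\mathcal E(f_1)\big).
\]
Since $1/n=o(A^{-2})$, we get $\operatorname{Var}f_1=o(A^{-2})\,\mathcal E(f_1)$.\qed

\appendix

\section{A Liouville theorem}

\begin{lemma}\label{liou}
Let $\theta\in\{0,1\}$, $c>0$ and $Y_0(z)=-cz^{2k}\sqrt z\sqrt{1+\theta z}$. Let $Z$ be analytic in $\C_+$, with $Z^2=Y_0^2+p$ for a real polynomial $p$ of degree at most $2k-1$. Suppose that $Z/Y_0\to1$ along the imaginary axis and that $\im Z\le0$ on $\R$. Then $Z=Y_0$.
\end{lemma}

\begin{proof}
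Suppose that $p\ne0$, and put $G=Z+Y_0$. This function is algebraic and continuous up to $\R$. It satisfies $\im G\le0$ on $\R$ and $G\sim2Y_0$ at infinity. Since $G\,(Z-Y_0)=p$, it has finitely many zeros.

Let $N$ be the number of zeros of $G$ in $\C_+$, and let $d_x$ be the orders of its real zeros. Let $\Theta$ be the total increment of $\arg G\in[-\pi,0]$, from left to right, along the real intervals between the zeros. The argument principle gives
\[
2\pi N+\pi\sum_xd_x=\pi\Big(2k+\frac{1+\theta}2\Big)+\Theta .
\]
Only the maximal open intervals on which $\im G<0$ contribute to $\Theta$.

Let $I$ be the interval on which $\im Y_0<0$, that is, $(-1,0)$ if $\theta=1$ and $(-\infty,0)$ if $\theta=0$. The maximal interval containing $I$ contributes at least $-\pi(1+\theta)/2$. For $\theta=0$ we use here that $\arg G\to-\pi/2$ at $-\infty$.

Any other maximal interval is bounded and disjoint from $\bar I$. On it, $Z$ is purely imaginary and $\re G=Y_0$ has a fixed sign. At both of its ends, $Z$ vanishes. So it contributes $0$ unless one of its ends lies in $\partial I$. In that case it contributes at least $-\pi/2$, and $Z-Y_0$ vanishes at that end to order at least $\frac12$. Let $e$ be the number of these exceptional intervals. Counting the zeros of $p$, including the conjugates of those in $\C_+$, we obtain
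\[
\deg p\ge2N+\sum_xd_x+\frac e2\ge2k,
\]
a contradiction. So $p=0$ and $Z=Y_0$.
\end{proof}

\section{The Hessian on rigid configurations}

\begin{lemma}\label{hess}
Let $\delta$ be small enough. For every $T$ there are $c_T,C_T>0$ such that, for large $n$,
\[
\operatorname{Hess}H\ge\operatorname{diag}\big(c_T\,j^\zeta-C_T\big)_{j\le n}\qquad\text{on }\cB_T .
\]
\end{lemma}

\begin{proof}
We use the ground state substitution familiar from fractional Hardy inequalities \cite{FS}. Put
\[
v(y)=\frac{\sqrt{|y|}}{M_n(y/A)\,|\Pi_n(y)|}\quad\text{for }y\le-R_0,\qquad v(y)=v(-R_0)\quad\text{for }y\ge-R_0 .
\]
For $y<-R_0$ we have $v\asymp|y|^{-\alpha}$ and $|v^{(j)}|\le Cv/|y|^j$ for $j=1,2$. Also $\pi v\varrho=\sqrt{1+y/A}$ on $[-A,-R_0]$.

Let $\kappa(r)=\min(1,r^{-2})$ and $v_i=v(x_i)$. Since
\[
(u_i-u_j)^2\ge u_i^2(1-v_j/v_i)+u_j^2(1-v_i/v_j),
\]
we have $\operatorname{Hess}H\ge\operatorname{diag}(w(x_i))$, where
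\[
w(x)=U''(x)+\sum_j\psi(x_j),\qquad \psi(y)=\kappa(x-y)\Big(1-\frac{v(y)}{v(x)}\Big).
\]
On $\cB_T$ we have $j\le C_T\langle x_j\rangle^{\alpha+1}$. So it suffices to prove that
\[
w(x)\ge c|x|^{\alpha-1}-C_T\qquad\text{for }-(1+\delta)A\le x\le T .
\]

Let $x\le-4R_0$. The derivative $|\psi'(y)|$ is at most
\[
\begin{cases}
C\kappa(x-y)/|x| & \text{for }|y-x|\le|x|/2,\\
C|y|^{-3} & \text{for }y<3x/2,\\
C_T|x|^{\alpha-2}\langle y\rangle^{-\alpha-1} & \text{for }x/2<y\le T.
\end{cases}
\]
So replacing $\sum\psi(x_j)$ by $\int\psi\varrho$ costs at most $\int|\psi'|\,|\sN-\cN|\le C_T|x|^{\alpha-2}$.

Next replace $\kappa(r)$ by $r^{-2}$, and take a principal value. This affects only $|x-y|<1$, where $|\varrho(y)-\varrho(x)|\le C|x|^{\alpha-1/2}|x-y|^{1/2}$. So it costs $O(|x|^{\alpha-3/2})$. We are left with
\[
w_0(x)=U''(x)+\pv\int\Big(1-\frac{v(y)}{v(x)}\Big)\frac{\varrho(y)}{(x-y)^2}\,dy .
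\]

We evaluate this using
\[
\int_{-A}^\infty\frac{\sqrt{1+y/A}}{(z-y)^2}\,dy=\frac{\pi}{2\sqrt{A(-z-A)}} .
\]
For real $z>-A$, the right side is purely imaginary, so the Hadamard finite part of the integral vanishes. For $x>-A$, $U''(x)$ is the finite part of $-\int\varrho(y)(x-y)^{-2}dy$. For $x<-A$, we have $U''+\int\varrho(y)(x-y)^{-2}dy=-Y'$ and $vY=\sqrt{-1-x/A}$. In both cases we obtain
\[
v(x)w_0(x)=\frac1\pi\int_{-R_0}^\infty\frac{\sqrt{1+y/A}}{(x-y)^2}\,dy-\int_{-R_0}^0\frac{v(y)\varrho(y)}{(x-y)^2}\,dy+1_{x<-A}\,v'(x)Y(x).
\]
The first term is at least $1/(2\pi|x|)$. The second is $O(x^{-2})$. The third is at most $C\sqrt\delta/|x|$ in absolute value, with $C$ independent of $\delta$. For small $\delta$, it follows that $w(x)\ge c|x|^{\alpha-1}$ whenever $x\le-R$, for some $R=R(T)$.

Finally, let $-R\le x\le T$, and put $\ell=2(R+T)$. On $\cB_T$ we have $\sum_j\kappa(x-x_j)v_j/v(x)\le C_T$. Integration by parts gives
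\[
U''(x)+\sum_{x_j\le-\ell}\frac1{(x-x_j)^2}=-\Phi_\ell'(x)+O_T(1),
\]
which is bounded by \eqref{Phi}. The remaining terms $\kappa(x-x_j)$ are nonnegative. Hence $w(x)\ge-C_T$.
\end{proof}

\end{document}
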